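\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theor}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\bfA}{\mathbf A}
\newcommand{\bfC}{\mathbf C}
\newcommand{\bfP}{\mathbf P}
\newcommand{\bfQ}{\mathbf Q}
\newcommand{\bfR}{\mathbf R}
\newcommand{\bfZ}{\mathbf Z}
\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calL}{\mathcal L}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}
\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\gtb}{\mathfrak b}
\newcommand{\gtm}{\mathfrak m}
\newcommand{\gtq}{\mathfrak q}
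\newcommand{\an}{{\rm an}}
\newcommand{\mon}{{\rm mon}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Julia sets with zero Lyapunov exponent]{Julia sets with zero Lyapunov exponent and skeletons of pluricanonical forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Berkovich spaces, Lyapunov exponents, K\"ahler seminorms, skeletons, complements.}

\begin{abstract}
Let $f$ be an endomorphism of $\bfP^n$ of degree at least two over $\bfC((t))$. We prove that the sum of the Lyapunov exponents of $f$ vanishes if and only if the support of its equilibrium measure lies in the Kontsevich--Soibelman skeleton of a log Calabi--Yau pair $(\bfP^n,\Delta)$, and in particular in a finite polyhedral complex. The index of the pair is bounded in terms of $n$ alone. This extends to all dimensions a rigidity theorem of Favre and Rivera-Letelier for rational maps of the line, and it characterizes the meromorphic families of complex endomorphisms whose Lyapunov exponents grow more slowly than $\log|t|^{-1}$.
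\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
A complex endomorphism of $\bfP^n$ with the smallest possible Lyapunov exponents is very special: it is a Latt\`es map, by Zdunik \cite{Zdunik} for $n=1$ and by Berteloot and Dupont \cite{BD} in general. We study the non-archimedean version of this extremal problem.

It arises from degenerations. A family $f_t$ of endomorphisms of $\bfP^n(\bfC)$, holomorphic on a punctured disc and meromorphic at $t=0$, defines an endomorphism $f$ over $\bfC((t))$. The latter has an equilibrium measure $\mu$ on the Berkovich projective space \cite{CL}, and a sum of Lyapunov exponents $\Lambda(f)=\int\log\|\det df\|\,d\mu$. Favre \cite{Favre} proved that the equilibrium measures of $f_t$ converge to $\mu$ in the hybrid space, and that the sum $L(f_t)$ of the Lyapunov exponents of $f_t$ satisfies
\begin{equation}\label{favreeq}
L(f_t)=\Lambda(f)\log|t|^{-1}+o(\log|t|^{-1}).
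\end{equation}
Thus $\Lambda(f)\ge0$, and one wants to know when equality holds.

For $n=1$ this is answered by the work of Favre and Rivera-Letelier \cite{FRL}. The exponent vanishes exactly when the support of $\mu$ lies in a segment of the hyperbolic part of the Berkovich line. Then $f$ either has potential good reduction or is what they call an affine Bernoulli map. Degenerating Latt\`es maps, for which the support is a segment, and McMullen maps, for which it is a Cantor set, are examples. Their arguments use the tree structure of the line and the theory of interval maps. As far as we know, no characterization was available for $n\ge2$. We show that in general the role of the segment is played by the skeleton of a pluricanonical form with logarithmic poles, in the sense of Kontsevich--Soibelman \cite{KS} and Musta\c{t}\u{a}--Nicaise \cite{MN}.

\subsection{Methods}

\subsubsection{The postcritical potential}
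We use the K\"ahler seminorm on differential forms defined by Temkin \cite{Temkin}. In residue characteristic zero it is preserved by \'etale maps, so the logarithm of the Jacobian of $f$ is a coboundary wherever the seminorm is non-zero. On the line this is the relation between the derivative and the diameter used in \cite{FRL}. Averaging the coboundary equation over preimages, we obtain a function $B$ which satisfies
$$\calL B=B+\Lambda(f),$$
where $\calL$ is the transfer operator. This function is the log discrepancy of an infinite divisor of anticanonical degree supported on the postcritical set. If $\Lambda(f)=0$, then every preimage of a minimum point of $B$ is again a minimum point.

\subsubsection{Complements}
To control the minimum points we use Birkar's boundedness of complements \cite{Birkar}. The idea of placing valuations on complements from a bounded family, and of passing to a limit in that family, is due to Xu \cite{Xu} and Blum--Liu--Xu \cite{BLX}. The Diophantine approximation of valuations that goes with it comes from Li--Xu \cite{LX}. We adapt these techniques to a fibration over a curve and to an infinite set of valuations. The resulting skeleton can be unbounded, and a separate dynamical argument shows that the support of $\mu$ does not reach its boundary.

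\subsection{Overview of the paper and main results}
Let $K=\bfC((t))$ and $X=\bfP^n_K$, with coordinates $z_0,\dots,z_n$. Put
$$\theta=\sum_i(-1)^iz_i\,dz_0\wedge\dots\wedge\widehat{dz_i}\wedge\dots\wedge dz_n.$$
A non-zero form $Q\in K[z]$ of degree $N(n+1)$ defines a rational pluricanonical form $\theta^{\otimes N}/Q$. Its {\em skeleton} $\Sk(Q)$ is the set of monomial (or Abhyankar) points of $X^\an$ at which the K\"ahler seminorm of this form is maximal. By the {\em Julia set} $\calJ$ of an endomorphism we mean the support of its equilibrium measure.

\begin{theor}\label{mainth}
For each $n$ there is an integer $N\ge1$ such that, for any endomorphism $f$ of $X$ of degree $d\ge2$, the following conditions are equivalent:

(i) $\Lambda(f)=0$.

(ii) The set of points where the K\"ahler seminorm on the canonical sheaf is non-zero has positive $\mu$-measure.

(iii) Every point of $\calJ$ is monomial.

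(iv) There is a form $Q$ of degree $N(n+1)$ such that $(X,\frac1N\dv Q)$ is log canonical and $\calJ\subseteq\Sk(Q)$.

If they hold, then $\calJ$ lies in a finite union of compact polytopes in $\Sk(Q)$.
\end{theor}

Note that $N$ does not depend on $d$. Together with (\ref{favreeq}) the theorem gives the following.

\begin{cor}
Let $f_t$ be a meromorphic family of endomorphisms of $\bfP^n(\bfC)$ of degree $d\ge2$. Then $L(f_t)=o(\log|t|^{-1})$ if and only if the hybrid limit of the equilibrium measures of $f_t$ is supported on a compact subset of a skeleton $\Sk(Q)$ as in Theorem~\ref{mainth}(iv).
\end{cor}

Section~\ref{prelimsec} collects the facts we need about seminorms and skeletons. In Section~\ref{potsec} we construct the potential $B$. Section~\ref{minsec} contains no dynamics; it describes the minimality loci of such potentials. The theorem is proved in Section~\ref{proofsec}.

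\begin{rem}
We only treat the ground field $\bfC((t))$. Non-discrete fields and positive residue characteristic are not covered, and we do not classify the induced dynamics on the skeleton.
\end{rem}

\section{Seminorms and skeletons}\label{prelimsec}

\subsection{Conventions}

\subsubsection{Forms}
Let $R=\bfC[[t]]$ and $|t|=\exp(-1)$. A {\em form} is a non-zero homogeneous polynomial in $K[z]$, and a {\em system} of degree $\ell$ is a non-empty finite set of forms of degree $\ell$. For $x\in X^\an$ with homogeneous coordinates $z$ we put $\|z\|=\max|z_i|$ and
$$v_x(P)=-\log\bigl(|P(z)|/\|z\|^{\ell}\bigr),\qquad v_x(\calP)=\min_{P\in\calP}v_x(P).$$
Any valuation of the function field is evaluated on forms with the same normalization. The Gauss point is denoted $x_0$. Thus $v_{x_0}(P)$ is the least valuation of a coefficient of $P$, and $v_x(P)\ge v_{x_0}(P)$.

\subsubsection{Monomial points}
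Let $X^\mon\subset X^\an$ be the set of monomial points, and let $\calX=\bfP^n_\bfC\times\bfA^1$, where $t$ is the coordinate on $\bfA^1$. Since $\bfC(t)$ is dense in $K$, the map $x\mapsto v_x$ identifies $X^\mon$ with the set of quasi-monomial valuations $v$ on $\calX$, or equivalently on $\bfP^n_R$, such that $v(t)=1$. The log discrepancy $A(v)$ is the same on these two schemes. A prime divisor $E$ over $\calX$ is {\em vertical} if $\ord_E(t)>0$. It then defines a point $x_E\in X^\mon$.

\subsubsection{Retractions}\label{retrsec}
We use the following facts from \cite[Sections~3--5]{JM}, which hold on both schemes. A simple normal crossing (snc) divisor on a regular birational model defines a finite cone complex of monomial valuations. On each cone $A$ is linear and positive away from $0$, and $v\mapsto v(P)$ is continuous and concave. There is a retraction $r$ onto the complex that preserves the values on the components of the divisor. For a quasi-monomial $v$ one has $A(v)\ge A(r(v))$, with equality only if $v=r(v)$. Log resolutions over $R$ exist by \cite{Temkin-desing}.

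\subsection{The discrepancy function}

\subsubsection{The K\"ahler seminorm}\label{kahlersec}
The K\"ahler seminorm on $\Omega_{X^\an}$ is the maximal seminorm for which $\|dh\|\le|h|$. It induces seminorms on pluricanonical forms. If $|z_0|=\|z\|$ at $x$ and $y_i=z_i/z_0$, we set
$$a(x)=-\log\|dy_1\wedge\dots\wedge dy_n\|_x\in[0,\infty],$$
and similarly in the other charts. So $\|\theta^{\otimes N}/Q\|_x=\exp(v_x(Q)-Na(x))$ if $Q(x)\neq0$. Since the residue characteristic is zero, the following properties hold by \cite[\S\S5.6, 6.1, 8.1, 8.3]{Temkin}:
\begin{itemize}
\item[(K1)] The function $a$ is lower semicontinuous.
\item[(K2)] Pullback under a morphism that is \'etale at $x$ preserves the seminorm at $x$.
\item[(K3)] If $x\in X^\mon$ then $a(x)=A(v_x)-1$. In particular, $a(x)<\infty$.
\end{itemize}
Here (K2) is the invariance of the seminorm under tame extensions of completed residue fields, and (K3) is the comparison with the weight function of \cite{MN}.

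\begin{lem}\label{izumilem}
If $\calP$ is a system of degree $\ell$ and $a(x)<\infty$, then
$$0\le v_x(\calP)-v_{x_0}(\calP)\le\ell\,a(x).$$
\end{lem}
\begin{proof}
It suffices to prove the upper bound for one form $P$ with $v_{x_0}(P)=0$. We can assume that $|z_0|=\|z\|$ at $x$. For $h\in K[y]$, replacing $dy_i$ by $dh$ in $dy_1\wedge\dots\wedge dy_n$ multiplies this form by $\partial_ih$, and the result has seminorm at most $|h(x)|$. Hence $|\partial_ih(x)|\le\exp(a(x))|h(x)|$. Let $h=P(1,y)$, and let $y^I$ have maximal degree among the monomials of $h$ whose coefficient is a unit. Then $|\partial^Ih(x)|=1$, and so $1\le\exp(\ell a(x))|h(x)|$.
\end{proof}

\subsection{Skeletons}
A form $Q$ of degree $N(n+1)$ is called {\em admissible} if $v_x(Q)\le Na(x)$ for all $x\in X^\mon$, with equality for at least one $x$. In this case $\Sk(Q)$ is the set where equality holds.

\begin{lem}\label{sklem}
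Assume that $Q$ is admissible. Then $(X,\frac1N\dv Q)$ is log canonical, and there is a finite cone complex $\calC$ of monomial valuations on a regular model of $\bfP^n_R$ such that $\Sk(Q)=\{v\in\calC\mid v(t)=1\}$. Each set $\Sk(Q)\cap\{a\le c\}$ is a finite union of compact polytopes, and $Q$ vanishes on $\overline{\Sk(Q)}\setminus\Sk(Q)$.
\end{lem}
\begin{proof}
Take a log resolution of $\bfP^n_R$, $\dv Q$ and the closed fiber. The function $\Phi(v)=A(v)-v(t)-v(Q)/N$ is linear on the cones of the resulting snc divisor, and it is non-negative where $v(t)>0$. Every component of the divisor meets the closed fiber, so by continuity $\Phi(\ord_E)\ge0$ for every component $E$. This gives log canonicity. By \S\ref{retrsec}, a quasi-monomial valuation satisfies $\Phi(v)=0$ if and only if it lies in the complex $\calC$ of the components with $\Phi(\ord_E)=0$. The sublevel sets of $A$ in $\calC$ are finite unions of compact polytopes. The last claim follows because $Na=v_x(Q)$ on $\Sk(Q)$ and $x\mapsto v_x(Q)$ is continuous.
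\end{proof}

\section{The postcritical potential}\label{potsec}
Fix an endomorphism $f$ of degree $d\ge2$ and a homogeneous lift $F\colon\bfA^{n+1}_K\to\bfA^{n+1}_K$. Let $G(z)=\lim d^{-m}\log\|F^m(z)\|$ be the Green function. Then $G\circ F=dG$, and $g=G-\log\|z\|$ is a continuous function on $X^\an$. For a system $\calP$ of degree $\ell$ put
$$u_\calP=\max_{P\in\calP}\log|P|-\ell G=-v_x(\calP)-\ell g.$$
The letter $C$ denotes constants that depend only on $f$.

\subsection{The equilibrium measure}

\subsubsection{The transfer operator}
Let $u$ be a function on $X^\an$ and $x\in X^\an$. We define $\calL u(x)$ as the average of $u$ over the $d^n$ preimages of a geometric point over $x$, counted with multiplicities. Thus $\calL(u\circ f)=u$.

The map $F$ is finite and flat of degree $d^{n+1}$. For a system $\calP=\{P_i\}$ of degree $\ell$, take the norm of $\sum\lambda_iP_i$ with respect to $F$, where the $\lambda_i$ are indeterminates. Its non-zero coefficients form a system $\Nm\calP$ of degree $\ell d^n$. The Gauss norm in $\lambda$ is multiplicative and $G\circ F=dG$, hence
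\begin{equation}\label{normeq}
\calL u_\calP=d^{-n-1}u_{\Nm\calP}.
\end{equation}
If $\calP$ has no base points, then $u_\calP$ and $u_{\Nm\calP}$ are continuous. The span of such functions $u_\calP$ contains all model functions, so it is dense in the space of continuous functions by \cite[Theorem~7.12]{Gubler}. It follows that $\calL$ preserves continuity.

\begin{lem}\label{equilem}
There is a Radon probability measure $\mu$ such that
\begin{equation}\label{rateeq}
\Bigl|\calL^mu_\calP(x)-\int u_\calP\,d\mu\Bigr|\le C\ell d^{-m}(a(x)+1)
\end{equation}
for every system $\calP$ of degree $\ell$ and every $x$ with $a(x)<\infty$. For such $x$ and continuous $u$ we have $\calL^mu(x)\to\int u\,d\mu$.
\end{lem}
\begin{proof}
By (\ref{normeq}) and Lemma~\ref{izumilem},
$$|\calL^mu_\calP(x)-\calL^mu_\calP(x_0)|\le C\ell d^{-m}(a(x)+1).$$
Averaging over the preimages $x$ of $x_0$, which are monomial, we see that consecutive terms of the sequence $\calL^mu_\calP(x_0)$ differ by at most $C\ell d^{-m}$. By density, $\calL^mu(x)$ converges for every continuous $u$ to a limit independent of $x$. This defines $\mu$ and proves (\ref{rateeq}) for systems without base points. For a general $\calP$, add to it the monomials of degree $\ell$ multiplied by $t^M$, and let $M\to\infty$ using monotone convergence.
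\end{proof}

\subsubsection{The Julia set}\label{juliasec}
The measure $\mu$ is the limit of the normalized pullbacks of the Dirac mass at $x_0$, so it is the equilibrium measure of \cite{CL} and \cite{Favre}. It satisfies $\int\calL u\,d\mu=\int u\,d\mu$, and hence it is $f$-invariant. Each $u_P$ is integrable by (\ref{rateeq}), so $\mu$ does not charge proper subvarieties.

The set $\calJ$ is totally invariant. Indeed, $f(\calJ)\subseteq\calJ$ by invariance of $\mu$. If $x\notin\calJ$, take a continuous $u\ge0$ that vanishes on $\calJ$ but not at $x$. Then $\calL u$ vanishes on $\calJ$ but not at $f(x)$.

\subsection{The coboundary equation}
Let $\Jac$ be the Jacobian determinant of $F$, a form of degree $(n+1)(d-1)$. Set
$$j=u_{\Jac},\qquad b=a+(n+1)g.$$
The function $j$ differs from $\log\|\det df\|$ by the coboundary of the continuous function $(n+1)g$, so $\Lambda=\Lambda(f)=\int j\,d\mu$. We have $F^*\theta=d^{-1}\Jac\cdot\,\theta$. Therefore, if $\Jac(x)\neq0$ then (K2) gives
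$$a(f(x))-(n+1)\log\|F(z)\|=a(x)-(n+1)\log\|z\|-\log|\Jac(z)|,$$
that is,
\begin{equation}\label{cobeq}
b(f(x))=b(x)-j(x).
\end{equation}

\begin{lem}\label{easylem}
If the set $S=\{a<\infty\}$ has positive $\mu$-measure, then $\Lambda=0$.
\end{lem}
\begin{proof}
The set $S$ is Borel by (K1), and $f^{-1}(S)=S$ up to a null set by (\ref{cobeq}). Put $b_c=\min(b,c)$. The functions $b_c-b_c\circ f$ have integral zero. They are dominated by $|j|$ and tend to $1_Sj$ almost everywhere as $c\to\infty$. So $\int_Sj\,d\mu=0$.

The identity $\int(u\circ f^m)j\,d\mu=\int u\,\calL^mj\,d\mu$ holds for continuous $u$, and by approximation for $u=1_S$. Hence $\int_S\calL^mj\,d\mu=0$ for all $m$. On the other hand, $\calL^mj$ has mean $\Lambda$, and it is at most $\Lambda+Cd^{-m}$ everywhere by (\ref{normeq}), (\ref{rateeq}) and the inequality $v_x\ge v_{x_0}$. So $\calL^mj\to\Lambda$ in $L^1(\mu)$, and $\Lambda\mu(S)=0$.
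\end{proof}

\subsection{The potential}

\subsubsection{The definition}
For $i\ge1$ let $P_i$ be the form $\Nm^i(\Jac)$, rescaled so that $v_{x_0}(P_i)=0$. Its zero set is the $i$-th image of the critical set, and its degree is $\ell_i=(n+1)(d-1)d^{ni}$. Put $c_i=d^{-(n+1)i}$, so that $\sum_ic_i\ell_i=n+1$. The {\em postcritical potential} is
\begin{equation}\label{Beq}
B(x)=a(x)-\sum_{i\ge1}c_iv_x(P_i),\qquad x\in X^\mon.
\end{equation}
The series converges by Lemma~\ref{izumilem}. Note that $X^\mon$ is totally invariant and contains no critical points.

\begin{prop}\label{potprop}
(i) There is a constant $\kappa$ such that $\calL^mb(x)-m\Lambda\to B(x)+\kappa$ for all $x\in X^\mon$. In particular, $\calL B=B+\Lambda$.

(ii) If $\Lambda=0$, then $\beta=\inf B$ is finite, and there is $c_0$ such that the infimum of $B$ on $X^\mon\cap\{a\le c_0\}$ equals $\beta$.
\end{prop}
\begin{proof}
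(i) By (\ref{cobeq}), $\calL^mb=b+\sum_{i=1}^m\calL^ij$. By (\ref{normeq}),
$$\calL^ij(x)=\calL^ij(x_0)-c_iv_x(P_i)-c_i\ell_i(g(x)-g(x_0)).$$
Furthermore, $\calL^ij(x_0)=\Lambda+O(d^{-i})$ by (\ref{rateeq}). Summing over $i$, the terms with $g(x)$ cancel in the limit because $\sum c_i\ell_i=n+1$. This proves the convergence. The formula for $\calL B$ follows since $\calL$ is a finite average.

(ii) The function $b$ is bounded below, hence so is $B$ by (i). Let $0<\varepsilon\le1$ and choose $x$ with $B(x)\le\beta+\varepsilon$. Consider averages over the $m$-th preimages of $x$. The average of the non-negative function $B-\beta$ is at most $\varepsilon$. By (i), for large $m$ the average of $a$ is at most a constant $C>0$ independent of $\varepsilon$. By Markov's inequality, some preimage satisfies both $B\le\beta+3\varepsilon$ and $a\le3C$.
\end{proof}

\section{Minimality loci}\label{minsec}
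In this section $B$ is any function of the form (\ref{Beq}), where $c_i\in\bfQ_{>0}$, the forms $P_i$ have degrees $\ell_i\ge1$ and satisfy $v_{x_0}(P_i)=0$, and $\sum c_i\ell_i=n+1$. We assume that $B$ satisfies the conclusion of Proposition~\ref{potprop}(ii), and we put
$$\Sigma=\{x\in X^\mon\mid B(x)=\beta\}.$$

\subsection{Complements}

\subsubsection{The choice of $N$}\label{birkarsec}
By \cite[Theorem~1.8]{Birkar} there is $N=N(n)$ with the following property. Assume that $Y\to\bfA^1$ is a projective contraction of Fano type with $\dim Y=n+1$. Assume that $(Y,\Xi)$ is log canonical, the coefficients of $\Xi$ are of the form $1-1/k$ with $k\in\bfZ_{>0}$, and $-(K_Y+\Xi)$ is nef over $\bfA^1$. Then over a neighborhood of $0$ there is $\Xi^+\ge\Xi$ such that $(Y,\Xi^+)$ is log canonical and $N(K_Y+\Xi^+)\sim0$. We fix this $N$ from now on.

\subsubsection{Vertical systems}
A system of degree $\ell\ge1$ is called {\em vertical} if it lies in $\bfC[t][z]$ and contains all monomials of degree $\ell$ multiplied by some power of $t$.

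\begin{lem}\label{complem}
Let $\calP_1,\dots,\calP_r$ be vertical systems, let $s_i\in\bfQ_{>0}$ satisfy $\sum s_i\deg\calP_i<n+1$, and let $\gamma\in\bfR$. Assume that
$$\Psi(v)=A(v)-\sum s_iv(\calP_i)-\gamma v(t)$$
is non-negative on all vertical divisors. Let $\calE$ be a non-empty finite set of vertical divisors with $\Psi(\ord_E)<\frac1{N+1}$. Then there is an admissible $Q$ such that $x_E\in\Sk(Q)$ for all $E\in\calE$.
\end{lem}
\begin{proof}
Decreasing $\gamma$ slightly, we can assume that it is rational and that $\Psi>0$ on vertical divisors. Adding the system $\{z_0,\dots,z_n\}$, which does not change $\Psi$, we can assume that $\sum s_i\deg\calP_i=n+1$.

Let $W\to\calX$ be a projective log resolution of the systems and of the fiber $\calX_0$. We choose it to be an isomorphism over $t\neq0$ and to contain the divisors of $\calE$. For a large integer $k$ put $\Delta=\gamma\calX_0+\sum_i\frac{s_i}k(D_{i1}+\dots+D_{ik})$, where the $D_{ij}$ are general members of the linear system spanned by $\calP_i$ over $\bfC$. Then $K_\calX+\Delta\sim_\bfQ0$. The crepant pullback $\Delta_W$ is snc, and its coefficient along a component $E$ of $W_0$ is $1-\Psi(\ord_E)<1$. These coefficients may be negative, so we first change the model.

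Choose a $\bfQ$-divisor $\Theta\ge0$ whose support consists exactly of the components of $W_0$ outside $\calE$, and such that $\Delta_W+\Theta$ has coefficients in $[0,1)$. This boundary is klt and big over $\bfA^1$, and $K_W+\Delta_W+\Theta\sim_\bfQ\Theta$. By \cite[Corollary~1.4.2]{BCHM}, its minimal model program with scaling over $\bfA^1$ ends with a $\bfQ$-factorial model $Y$ on which $\Theta_Y$ is relatively nef. Only components of $\Theta$ are contracted. So $\Theta_Y$ is an effective nef divisor supported on a proper part of the connected fiber $Y_0$, and hence $\Theta_Y=0$. Thus $\Delta_Y$ is effective and relatively big, $(Y,\Delta_Y)$ is klt, and $K_Y+\Delta_Y\sim_\bfQ0$.

Put $\Xi=\frac N{N+1}\sum_{E\in\calE}E$ on $Y$. By assumption $\Xi\le\Delta_Y$. Run the program for $K_Y+\Delta_Y+\varepsilon(\Delta_Y-\Xi)\sim_\bfQ-\varepsilon(K_Y+\Xi)$, with a small rational $\varepsilon>0$. It ends with a model $Y'$ on which $-(K_{Y'}+\Xi')$ is relatively nef. The pair $(Y',\Delta_{Y'})$ is still klt and Calabi--Yau with relatively big boundary. So $Y'$ is of Fano type over $\bfA^1$, and $(Y',\Xi')$ is klt. Let $\Xi^+\ge\Xi'$ be as in \S\ref{birkarsec}.

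Neither program changes the generic fiber $\bfP^n_{\bfC(t)}$. Therefore $-N\Xi^+$ is, over a neighborhood of $0$, the divisor of $(\theta\wedge dt/t)^{\otimes N}/Q$ for a form $Q\in\bfC(t)[z]$ of degree $N(n+1)$. For a quasi-monomial $v$ with $v(t)>0$ we obtain
$$A(v)-v(t)-v(Q)/N=A_{Y',\Xi^+}(v)\ge0.$$
Steps of a program for $-(K_Y+\Xi)$ do not increase the log discrepancies of $(Y,\Xi)$. So for $E\in\calE$ we have
$$A_{Y',\Xi^+}(\ord_E)\le A_{Y',\Xi'}(\ord_E)\le A_{Y,\Xi}(\ord_E)=\tfrac1{N+1}.$$
The left-hand side lies in $\frac1N\bfZ_{\ge0}$, hence it vanishes.
\end{proof}

\subsubsection{Truncations}
Let $\calP_{i,m}$ be the vertical system consisting of the truncation of $P_i$ modulo $t^m$ and the monomials of degree $\ell_i$ multiplied by $t^m$. Then $v_x(\calP_{i,m})=\min(v_x(P_i),m)$. Put
$$B_m(x)=a(x)-\sum_{i\le m}c_iv_x(\calP_{i,m}).$$
The functions $B_m$ decrease to $B$. By Lemma~\ref{izumilem} the convergence is uniform on each set $X^\mon\cap\{a\le c\}$.

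\subsection{Existence of a minimum}

\begin{prop}\label{existprop}
The set $\Sigma$ is not empty.
\end{prop}
\begin{proof}
Step 1. {\it There are points $x_k\in X^\mon$ and admissible forms $Q_k$, $k\ge1$, such that $x_k\in\Sk(Q_k)$, $a(x_k)\le c_0+1$ and $B(x_k)\to\beta$.}
Choose $y$ and then $m$ so that $a(y)\le c_0$ and $B_m(y)<\beta+1/k$. By \S\ref{retrsec}, the function $B_m+a/k$ attains its minimum on $X^\mon$ at a point $x_k=x_E$, where $E$ is a component of the closed fiber of a log resolution of the systems $\calP_{i,m}$, $i\le m$. Apply Lemma~\ref{complem} with $s_i=c_i/(1+1/k)$, $\calE=\{E\}$, and the $\gamma$ for which $\Psi(\ord_E)=0$. This gives $Q_k$. The other two properties follow from
$$\beta+a(x_k)/k\le B(x_k)+a(x_k)/k\le B_m(y)+a(y)/k\le\beta+(c_0+1)/k.$$

Step 2. {\it The points $x_k$ are monomial on models from a bounded family.}
Fix an integer $M>N(n+1)(c_0+1)$. Since $v_{x_k}(Q_k)\ge0$, Lemma~\ref{izumilem} gives $v_{x_0}(Q_k)\ge-M$. So the truncation $q_k$ of $t^MQ_k$ modulo $t^{2M}$ lies in a fixed finite-dimensional space $T\subset\bfC[t][z]$. For $q\in T$ let $\gtb_q$ be the ideal $(q,t^{2M})$ on $\calX$. For $x\in X^\mon$ we have
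$$v_x(\gtb_{q_k})=M+\min(v_x(Q_k),M)\le M+Na(x),$$
with equality at $x_k$. Take any log resolution of $t\gtb_{q_k}$ that is an isomorphism over $t\neq0$. The associated retraction preserves the values on $\gtb_{q_k}$ and $t$, so it cannot decrease $a(x_k)$. By \S\ref{retrsec}, $x_k$ is monomial with respect to the closed fiber of this resolution.

Step 3. {\it Passage to the limit.}
Replacing $(q_k)$ by a subsequence, we can assume that it lies in an irreducible closed set $T'\subseteq T$ and that each proper closed subset of $T'$ contains $q_k$ for only finitely many $k$. Resolve $t\gtb_q$ over the geometric generic point of $T'$ and spread out. We obtain an irreducible variety $U$, \'etale over $T'$, and a family of log resolutions as in Step~2 parametrized by $U$. We can arrange that the divisor $t=0$ has relatively snc support and that its strata have irreducible fibers over $U$. Let $\mathcal D$ be the common dual complex, normalized by $v(t)=1$. It is compact, and each pair $(\alpha,s)\in\mathcal D\times U(\bfC)$ defines a point $x(\alpha,s)\in X^\mon$.

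By Step~2, $x_k=x(\alpha_k,s_k)$ for large $k$, where $s_k$ lies over $q_k$. Each dense open subset of $U$ contains almost all $s_k$. We can assume that $\alpha_k\to\alpha$.

The function $a(x(\cdot,s))$ is continuous and independent of $s$. Moreover, for each $m$ the continuous function $B_m(x(\cdot,s))$ is independent of $s$ in a dense open set $U_m\subseteq U$. Indeed, at the generic point of a stratum of the total space, a non-zero regular function is a finite sum of distinct monomials in the equations of the divisor with unit coefficients. These coefficients remain units at the generic point of the fiber of the stratum over a general $s$.

Since $\bfC$ is uncountable, there is a point $s\in\bigcap_mU_m(\bfC)$. Put $x_*=x(\alpha,s)$. Then $a(x_*)\le c_0+1$ and $B_m(x_*)=\lim_kB_m(x_k)$ for every $m$. By uniform convergence, $B(x_*)=\lim_kB(x_k)=\beta$.
\end{proof}

\subsection{A common skeleton}

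\begin{lem}\label{finitelem}
Every non-empty finite set $S\subseteq\Sigma$ is contained in $\Sk(Q)$ for an admissible $Q$.
\end{lem}
\begin{proof}
For quasi-monomial $v$ with $v(t)>0$ put
$$\Psi(v)=A(v)-\sum_ic_iv(P_i)-(1+\beta)v(t).$$
This is the homogeneous extension of $B-\beta$, so $\Psi\ge0$. Let $x\in S$. On a suitable snc model of $\calX$, the valuation $v_x$ is monomial with a weight vector $\alpha\in\bfR_{>0}^r$ whose entries are linearly independent over $\bfQ$, see \cite[Section~3]{JM}. As a function of the weights, $\Psi$ is finite, convex and homogeneous on $\bfR^r_{>0}$. So it is Lipschitz on a conical neighborhood of the ray $\bfR_{>0}\alpha$, and it vanishes on this ray.

By Kronecker's theorem, the vectors $p-\lambda\alpha$ with $p\in\bfZ^r$ and $\lambda\ge1$ are dense in $\bfR^r$. Choose finitely many of them, $p_k-\lambda_k\alpha$, that are very short and contain $0$ in their convex hull. Then $\alpha$ lies in the cone spanned by the $p_k$, and $\Psi(p_k)<\frac1{N+1}$. The valuation with weights $p_k$ is a positive integer multiple of $\ord_E$ for a vertical divisor $E$. Let $\calE$ be the set of all these divisors, for all $x\in S$.

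Let $\Psi_m\ge\Psi$ be the homogeneous extension of $B_m-\beta$. For large $m$ it is smaller than $\frac1{N+1}$ on $\calE$, so Lemma~\ref{complem} applies to $\Psi_m$ and gives an admissible $Q$. In the weights chosen for $x$, the function $A(v)-v(t)-v(Q)/N$ is non-negative, convex and homogeneous, and it vanishes at each $p_k$. Hence it vanishes at $\alpha$, that is, $x\in\Sk(Q)$.
\end{proof}

\begin{theor}\label{minth}
There is an admissible form $Q$ of degree $N(n+1)$ such that $\emptyset\neq\Sigma\subseteq\Sk(Q)$.
\end{theor}
\begin{proof}
Let $H$ and $H^\circ$ be the degree $N(n+1)$ parts of $K[z]$ and $R[z]$. For a non-empty $S\subseteq\Sigma$ put
$$H_S=\{Q\in H\mid v_x(Q)\ge Na(x)\text{ for all }x\in S\}.$$
If $S$ is finite, then $H_S$ is an $R$-lattice by Lemma~\ref{izumilem}, and it contains an admissible form by Lemma~\ref{finitelem}. These lattices form a decreasing filtered family, non-empty by Proposition~\ref{existprop}, whose intersection is $H_\Sigma$. Their images in $H/t^MH^\circ$ have finite length and therefore stabilize. Since $R$ is complete, the stable image is the image of $H_\Sigma$. So for each $M$ some element of $H_\Sigma$ is congruent to an admissible form modulo $t^MH^\circ$. Taking $M>Na(x)$ we obtain
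\begin{equation}\label{syseq}
\min_{Q\in H_\Sigma}v_x(Q)\le Na(x)\qquad\text{for all }x\in X^\mon.
\end{equation}

Let $\calP$ be a basis of the $R$-module $H_\Sigma$. Take a log resolution $\calY\to\bfP^n_R$ of the closed fiber and of the fractional ideal generated by $\calP$, and let $E$ be the resulting snc divisor. As in Lemma~\ref{sklem}, the inequality (\ref{syseq}) implies that $A(v)-v(t)-v(\calP)/N\ge0$ on all components of $E$.

Let $Q$ be a general $\bfC$-linear combination of the elements of $\calP$. Its divisor on $\calY$ is the sum of the fixed part and a free part $D$. By Bertini's theorem, $D$ is transversal to the strata of $E$ that lie in the closed fiber. Since $\calY$ is proper over $R$, the divisor $E+D$ is snc. The function $A(v)-v(t)-v(Q)/N$ is non-negative on the components of $E$ and equals $1-1/N$ on those of $D$. By \S\ref{retrsec} it is non-negative on $X^\mon$. It vanishes on $\Sigma$ because $Q\in H_\Sigma$.
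\end{proof}

\section{The Julia set}\label{proofsec}
We return to an endomorphism $f$ and its postcritical potential $B$. Until Section~\ref{endsec} we assume that $\Lambda=0$. By Proposition~\ref{potprop}(ii), Theorem~\ref{minth} applies and provides a form $Q$.

\subsection{Monomial points of the Julia set}

\begin{prop}\label{closureprop}
The set $\calJ^\circ=\calJ\cap X^\mon$ is totally invariant, dense in $\calJ$, and contained in $\Sk(Q)$.
\end{prop}
\begin{proof}
Since $\calL B=B$ and $B\ge\beta$, all preimages of a point of $\Sigma$ lie in $\Sigma$. Choose $x_*\in\Sigma$. Its iterated preimages equidistribute to $\mu$ by Lemma~\ref{equilem}. Hence $\calJ\subseteq\overline\Sigma\subseteq\overline{\Sk(Q)}$. A form does not vanish at monomial points, so Lemma~\ref{sklem} gives $\calJ^\circ=\calJ\setminus\{Q=0\}\subseteq\Sk(Q)$. This set has full measure, so it is dense in $\calJ$. It is totally invariant because $\calJ$ and $X^\mon$ are.
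\end{proof}

\subsection{Compactness}

\begin{prop}\label{compactprop}
The function $a$ is bounded on $\calJ^\circ$.
\end{prop}
\begin{proof}
Assume that it is not. Let $\calC$ be as in Lemma~\ref{sklem}. Let $\calC_\infty\subset\calC$ be the set of non-zero limits of sequences $s_iv_{x_i}$, where $x_i\in\calJ^\circ$ and $s_i>0$ tend to $0$. The sublevel sets of $A$ in $\calC$ are compact, so $\calC_\infty$ is a non-empty cone, closed in $\calC\setminus\{0\}$. Convergence in $\calC$ implies pointwise convergence on $K(X)^\times$. The elements $w\in\calC_\infty$ are non-trivial valuations of $K(X)$ that are trivial on $K$. Their centers form a finite set $\calZ$ of proper irreducible subvarieties of $X$. Passing to the limit in Lemma~\ref{izumilem} gives
\begin{equation}\label{horeq}
w(P)\le A(w)\deg P\qquad\text{for every form }P.
\end{equation}

Step 1. {\it Images and preimages.}
Let $w=\lim s_iv_{x_i}\in\calC_\infty$. By (\ref{cobeq}) and Lemma~\ref{izumilem},
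$$a(x)-C\le a(f(x))\le C(a(x)+1)\qquad\text{for }x\in X^\mon.$$
So a subsequence of $s_iv_{f(x_i)}$ converges in $\calC$. Its limit is the non-trivial valuation $f_*w$, and hence $f_*w\in\calC_\infty$.

Now let $m\ge1$ and $D=d^{nm}$. List the preimages $x_{i,1},\dots,x_{i,D}$ of $x_i$ under $f^m$ with multiplicities. After passing to a subsequence, $s_iv_{x_{i,l}}$ converges for each $l$ to a valuation $w_l$. It satisfies $f^m_*w_l=w$, so $w_l\in\calC_\infty$. Let $h\in K(X)^\times$, and let $T^D+\sum_k\sigma_kT^{D-k}$ be its characteristic polynomial with respect to $f^m$. The $\sigma_k$ are, up to sign, the elementary symmetric functions of the values of $h$ on a fiber. Evaluating at $x_i$ and passing to the limit we obtain
\begin{equation}\label{charpoleq}
w(\sigma_k)\ge k\min_lw_l(h),\qquad w(\sigma_D)=\sum_lw_l(h).
\end{equation}

Step 2. {\it Each $Z\in\calZ$ is totally invariant under an iterate of $f$.}
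By Step~1, $f$ maps $\calZ$ to itself. Let $w\in\calC_\infty$ have center $Z$, and take $m=1$ above. The centers of the $w_l$ are irreducible components of $f^{-1}(Z)$. Let $Z'$ be any such component. Choose $h$ regular at the generic points of $f^{-1}(Z)$, vanishing on $Z'$ and on no other component. Then $\sigma_D$ vanishes on $Z$, so $w_l(h)>0$ for some $l$ by (\ref{charpoleq}). Hence $Z'\in\calZ$. It follows that $f$ permutes the finite set $\calZ$ and that each $f^{-1}(Z)$ is irreducible. In the sequel $m$ is a multiple of the order of this permutation, so $f^{-m}(Z)=Z$.

Step 3. {\it A maximal $Z\in\calZ$ is superattracting.}
Let $(\calO,\gtm)$ be the local ring at the generic point of $Z$, and let $e=\dim\calO$. Fix $w\in\calC_\infty$ with center $Z$. The constants $C_i$ below do not depend on $m$.

There is $C_1$ such that $A(w')\le C_1w'(\gtm)$ for all $w'\in\calC_\infty$ with center $Z$. Otherwise, normalizing by $A(w')=1$ and taking a limit, we would get an element of $\calC_\infty$ that is non-negative on $\calO$ and has value $0$ on $\gtm$. Its center would strictly contain $Z$.

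The valuations $w_l$ from Step~1 have center $Z$. Fix a form $P$ that vanishes on $Z$. The components of $F^m$ have no common zeros and $w_l$ is trivial on $K$, so (\ref{horeq}) gives
$$0<w(P)=w_l(P\circ F^m)\le C_1d^m\deg(P)\,w_l(\gtm).$$
Hence there is an integer $r\le C_2d^m$ such that $r\,w_l(\gtm)\ge A(w)$ for all $l$.

By Step~2, $\calO$ is finite and free over itself via $f^m$. Let $0\neq h\in\gtm^r$. Then $\sigma_k\in\calO$, and $w(\sigma_k)\ge kA(w)$ by (\ref{charpoleq}). Izumi's inequality $w\le A(w)\ord_\gtm$, see \cite[Proposition~5.10]{JM}, shows that $\sigma_k\in\gtm^k$. So $h$ is integral over the parameter ideal $\gtq=(f^{m*}\gtm)\calO$. Thus $\gtm^r$ lies in the integral closure $\overline\gtq$.

The degree of $f^m$ is $d^{nm}$ and the degree of its restriction to $Z$ is $d^{(n-e)m}$. So the multiplicity of $\gtq$ is $d^{em}$. Assume that $\gtq$ contains an element of order $s$. Together with the $r$-th powers of $e-1$ general regular parameters, it generates an ideal of multiplicity $sr^{e-1}$ contained in $\overline\gtq$. Therefore $d^{em}\le sr^{e-1}$, and $s\ge d^m/C_3$. For large $m$ we get $\gtq\subseteq\gtm^{2n}$.

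Let $I$ be the ideal sheaf of $Z$. We have shown that $f^{m*}I$ lies in the symbolic power $I^{(2n)}$. On a smooth $n$-dimensional variety $I^{(2n)}\subseteq I^2$, by \cite{ELS} and \cite{HH}. So $f^{m*}I\subseteq I^2$.

Step 4. {\it The contradiction.}
Fix such an $m$, let $\calP$ be a system that generates $I$, and put $\rho(x)=v_x(\calP)$. By Step~3 there is a constant $c$ such that $\rho\circ f^m\ge2\rho-c$. So $f^{mk}$ maps the open set $U=\{\rho>c+1\}$ into $\{\rho>c+k\}$ for all $k$. Since $\mu$ is invariant, $\mu(U)\le\mu(Z^\an)=0$. Therefore $U$ does not meet $\calJ$, and $\rho$ is bounded on $\calJ$. Then $w(\calP)=\lim s_i\rho(x_i)=0$. This is impossible because $w$ has center $Z$.
\end{proof}

\subsection{Proof of Theorem~\ref{mainth}}\label{endsec}
Assume (i). By Propositions~\ref{closureprop} and~\ref{compactprop}, a dense subset of $\calJ$ lies in $\Sk(Q)\cap\{a\le c\}$ for some $c$. By Lemma~\ref{sklem} the latter set is a finite union of compact polytopes, so it contains $\calJ$, and $(X,\frac1N\dv Q)$ is log canonical. This proves (iv) and the last assertion of the theorem. Skeletons consist of monomial points, so (iv) implies (iii). By (K3), (iii) implies (ii). Finally, (ii) implies (i) by Lemma~\ref{easylem}.\qed

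\end{document}
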